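\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\Slow}{\mathrm{Slow}}
\newcommand{\Diff}{\mathrm{Diff}}

\begin{document}
\title{The sum rule: A doubly logarithmic phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the sum rule with $m$ choices, $m$ random edges are offered at each step, and the one whose end components have the smallest total size is added. It is a standard model of explosive percolation. For every $m\ge3$ we determine its critical behavior up to constant factors. After $(t_c+\eps)n$ steps the giant component has size of order $(\log\log 1/\eps)^{-1/(m-2)}n$. At $t_c$ the proportion of vertices in components larger than $k$ is of order $(\log\log k)^{-1/(m-2)}$. At $t_c-\eps$ the susceptibility is of order $\eps^{-1}(\log\log1/\eps)^{(2m-3)/(m-2)}$. Thus the transition is continuous, but the giant vanishes more slowly than any power of $1/\log(1/\eps)$. The proof follows a front of large components through the coagulation equations of the process and estimates the mass it leaves behind.
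\end{abstract}
\maketitle

\section{Introduction}

Start with $n$ isolated vertices and add uniformly random edges one at a time. Erd\H os and R\'enyi \cite{ER} showed that a giant component appears after about $n/2$ steps, and that $\eps n$ steps later its size is of order $\eps n$. Achlioptas asked what changes if each edge may be selected from a few random candidates. For bounded-size rules, which do not distinguish between large components, the answer is known. The critical time moves \cite{BF,SW}, but the barely subcritical regime, the critical window and the growth of the giant are of Erd\H os--R\'enyi type \cite{BBW1,BBW2,RW3}.

Rules that compare large components behave differently. On the basis of simulations, Achlioptas, D'Souza and Spencer \cite{ADS} proposed that the product and sum rules are discontinuous. Riordan and Warnke \cite{RW1} proved that all such rules are continuous. This leaves the question of how the giant does emerge. We answer it for the following process.

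\medskip\noindent\textbf{The sum rule with $m$ choices.} Let $G_0$ be the empty graph on $[n]$. Given $G_i$, draw $m$ independent uniform pairs of vertices. For each pair, add the sizes of the components containing its two vertices. Obtain $G_{i+1}$ by joining the first pair for which this sum is least.
\medskip

Write $N_k(t)$ for the number of vertices of $G_{\lfloor tn\rfloor}$ in components of size $k$, and $\mathcal C_1(t)$ for its largest component. We start from the following result.

\begin{Theorem}[{\cite[Theorem 1 and the remarks after it]{RW2}}]\label{t:rw}
There are $t_c\in(0,1]$ and continuous functions $\rho_k$ on $[0,t_c]$ such that $N_k(t)/n\to\rho_k(t)$ in probability for $t\le t_c$. For $t<t_c$ we have $\sum_k\rho_k(t)=1$, the $\rho_k$ decay exponentially in $k$ uniformly on $[0,t]$, and $|\mathcal C_1(t)|=O(\log n)$ with high probability. Moreover the susceptibility $\sum_kkN_k(t)/n$ converges in probability to $\chi(t)=\sum_kk\rho_k(t)$, and $\chi(t)\to\infty$ as $t\uparrow t_c$.
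\end{Theorem}

Our main result is as follows.

\begin{Theorem}[\textbf{Emergence of the giant}]\label{t:giant}
Fix $m\ge3$. There are $c,C,\eps_0\in(0,\infty)$ such that for each $\eps\in(0,\eps_0)$, with high probability,
\[
\frac{c\,n}{(\log\log 1/\eps)^{1/(m-2)}}\le|\mathcal C_1(t_c+\eps)|\le\frac{C\,n}{(\log\log 1/\eps)^{1/(m-2)}} .
\]
\end{Theorem}

It follows from a description of the process at and just before $t_c$.

\begin{Theorem}[\textbf{Critical and barely subcritical regimes}]\label{t:crit}
Fix $m\ge3$. As $k\to\infty$ and $\eps\downarrow0$,
\[
\sum_{i>k}\rho_i(t_c)\asymp(\log\log k)^{-1/(m-2)},\qquad
\chi(t_c-\eps)\asymp\eps^{-1}(\log\log1/\eps)^{(2m-3)/(m-2)} .
\]
\end{Theorem}

The case $m=2$ is not covered; see Section \ref{s:open}.

\subsection{Organization of the paper}
Section \ref{s:disc} discusses earlier work and the idea of the proof, and Section \ref{s:not} fixes notation. Section \ref{s:rate} gives basic estimates for the rate equations. Section \ref{s:front} constructs the front and shows that the components behind it freeze. Section \ref{s:main} obtains the sharp estimates and proves both theorems.

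\section{Discussion}\label{s:disc}

\subsection{Explosive percolation}
See \cite{DN} for a survey. The usual description of these transitions assumes a scaling form under which the giant grows like $\eps^\beta n$ for a small $\beta>0$ \cite{dC,HD}. Theorem \ref{t:giant} shows that this description fails for the sum rule with $m\ge3$.

The closest rigorous work is \cite{RW1,RW2}. The continuity proof in \cite{RW1} is quantitative. It gives upper bounds of order $(\log\log)^{-1/(2m-1)}$ for every rule that inspects $2m$ vertices. Our results show that the double logarithm in that general argument is attained by a natural rule. The front studied below is a precise version of the ``powder keg'' of Friedman and Landsberg \cite{FL}.

\subsection{Where the double logarithm comes from}
Near $t_c$, a small fraction $V$ of the vertices lies in components whose size is comparable to the largest typical size $\kappa$. We call them the front. Two of these components can merge only if every competing pair has at least as large a sum. So the front must wait for a few larger components, which then catalyze further mergers. In units of $1/(\kappa V^m)$, doubling $\kappa$ takes time of order $V^{-(m-2)}$. A component that has fallen behind is absorbed at a rate of order one. Each doubling should therefore leave behind a mass $\exp(-\Theta(V^{-(m-2)}))$, and this gives the theorems.

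There are two difficulties. First, the front might concentrate near a single size, and it would then absorb almost nothing while it waits. Second, a heavier front might be following it. Section \ref{s:first} proves a weak absorption bound that allows for both, and this rules out a second front. The mass left behind is then spread over very many scales. Absorbing some of it randomizes the sizes in the front, which improves the absorption bound. Iterating gives the sharp order.

\subsection{Open questions}\label{s:open}
For $m=2$ the same heuristic gives a waiting time of order $\log^2(1/V)$. We therefore expect a giant of density $\exp(-\Theta(\sqrt{\log\log1/\eps}))$. We have not proved this, because our exclusion of a second front needs a waiting time polynomial in $1/V$. It would also be interesting to find the leading constants, and to let $\eps$ depend on $n$.

\section{Notation}\label{s:not}
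Throughout, $m\ge3$ and $r=m-1$. The positive constants $c,C$ depend only on $m$ and on parameters declared fixed. We write $f\asymp g$ if $cg\le f\le Cg$. For real $x>0$ put
\[
F(x,t)=1-\sum_{y\le x}\rho_y(t),\qquad \mu(x,t)=\sum_y\rho_y(t)\Big(1\wedge\frac yx\Big),\qquad \chi_x(t)=\sum_{y\le x}y\rho_y(t),
\]
and $F_c=F(\cdot,t_c)$. We write $\rho(I)=\sum_{y\in I}\rho_y$ and often omit the time. A prime on a function of time denotes its derivative.

\section{The rate equations}\label{s:rate}

\subsection{A tagged particle}
For $t<t_c$ let
\[
H(z)=\sum_{x+y>z}\rho_x\rho_y,\qquad W(z)=\sum_{i=0}^rH(z-1)^iH(z)^{r-i}.
\]
Among $m$ independent pairs with law $\rho\otimes\rho$, the first of least sum equals $(x,y)$ with probability $\rho_x\rho_yW(x+y)$. Summing the expected increments of $N_k$ and using Theorem \ref{t:rw} gives
\[
\rho_k'=kW(k)\sum_{x+y=k}\rho_x\rho_y-2k\rho_k\sum_y\rho_yW(k+y).
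\]
As usual for coagulation equations (see \cite{DFT}), $\rho(t)$ is thus the law of a Markov process $X(t)$ which jumps
\begin{equation}\label{e:rate}
\text{from $x$ to $x+y$ at rate }2x\rho_yW(x+y).
\end{equation}
We call $X$ a \emph{particle} and $y$ its \emph{partner}. The \emph{mass} of a set of paths is its probability. The \emph{flux} of a class of jumps is their expected number. We often use the following \emph{symmetry}: the flux from $x$ with partner $y$ is $x/y$ times the flux from $y$ with partner $x$.

The functions $F,\mu,H,W$ decrease in the size and increase in time. Also
\begin{equation}\label{e:W}
H(z)^r\le W(z)\le mH(z-1)^r,\qquad H(z)\ge F(z)\vee F(z/2)^2 .
\end{equation}
Let $z>a$ be an integer and $1\le w\le w'$. Then $H(z-1)\le2F(a/2)$. Splitting according to the smaller member of the pair gives
\begin{align}
H(z-1)&\le2F(z-2w)+2F(w)F(a/2),\label{e:H1}\\
H(z-1)&\le2F(z-2w)+2F(w)F(z-2w')+2F(w')F(a/2).\label{e:H2}
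\end{align}
Finally, \eqref{e:rate} gives
\begin{equation}\label{e:crude}
\partial_tF(x)\le 2x\wedge CxF(x/2)^m .
\end{equation}

\subsection{Preliminary lemmas}
The first lemma is due to Riordan and Warnke. Part (a) is \cite[Lemma 4]{RW1}, and (c) is their continuity argument.

\begin{Lemma}\label{l:rw}
\textup{(a)} Fix $v>0$ and $k\ge1$. With high probability, whenever at least $vn$ vertices lie in components of size at least $k$ at a step $i\le n^2$, there is a component of size at least $vn/(2m)^2$ at step $i+\lceil4n/(kv^{2m-1})\rceil$.

\textup{(b)} For $t<t_c$ and $x>0$ we have $x(t_c-t)F(x,t)^{2m-1}\le C$.

\textup{(c)} For large $k$ we have $F_c(k)\le C(\log\log k)^{-1/(2m-1)}$.
\end{Lemma}
\begin{proof}
Part (b) follows from (a) and Theorem \ref{t:rw}. For (c), let $v=F_c(k)$, $C\le x\le k$ and $t=t_c-v/(8x)$. Then $F(x,t)\ge3v/4$ by \eqref{e:crude}, and $F(x',t)\le v/2$ for $x'=Cxv^{-2m}$ by (b). A particle of size at most $x'$ jumps at rate at most $2mx'$. Hence $F_c(x)-F_c(x')\ge(v/4)\exp(-Cv^{1-2m})$. Summing over disjoint intervals $(x,x']$ gives $\log k\le\exp(Cv^{1-2m})$.
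\end{proof}

The next lemma says that mass moves slowly into a region where there is little mass.

\begin{Lemma}[Leading edge]\label{l:edge}
Let $0<a<a'$, $\beta>0$, $w\ge1$ and $q\in\{1,r\}$. Let $\phi(u)=\log(u+\beta)$ if $q=1$, and $\phi(u)=-(u+\beta)^{1-r}/(r-1)$ if $q=r$. Let $\Psi$ be the average of $\phi(F(\xi))$ over $\xi\in[a,a']$, and let $F_*=F(a/2)$. At any time at which
\begin{equation}\label{e:hyp}
H(z-1)\le2F(z-2w)+2\beta\quad\text{for all integers }z>a,
\end{equation}
we have
\begin{equation}\label{e:edge}
\Psi'\le CF_*^{r-q}\sum_{x\le a',\,x+y>a}x\rho_x\rho_y\Big[\Big(1\wedge\frac y{a'-a}\Big)k(x+y)+\Big(\frac{F_*}\beta\Big)^q\frac w{a'-a}\Big].
\end{equation}
Here $k=1$ if $q=1$, and $k(z)=1\wedge\beta^{-r}W(z)$ if $q=r$. In particular, if $a'/a$ is fixed,
\begin{equation}\label{e:edge2}
\Psi'\le CF_*^{m-q}\big[a\mu(a)+w(F_*/\beta)^q\big].
\end{equation}
\end{Lemma}
\begin{proof}
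Jumps from $x$ to $z=x+y$ contribute to $(a'-a)\Psi'$ the amount
\[
2x\rho_x\rho_y\int_{[x,z)\cap[a,a']}\frac{W(z)}{(F(\xi)+\beta)^q}\,d\xi .
\]
The integrand is always at most $W(z)/\beta^q\le CF_*^r/\beta^q$. For $\xi\le z-2w$ it is also at most $CF_*^{r-q}$, by \eqref{e:W} and \eqref{e:hyp}. This proves \eqref{e:edge}. For \eqref{e:edge2}, note that one of $x,y$ exceeds $a/2$.
\end{proof}

We always have $\phi(F(a'))\le\Psi\le\phi(F(a))$. So for $q=r$ and $s<s'$,
\begin{equation}\label{e:use}
F(a,s)=O(\beta)\ \text{ and }\ \Psi(s')-\Psi(s)\le c\beta^{1-r}\quad\Longrightarrow\quad F(a',s')=O(\beta).
\end{equation}

The last two lemmas concern mass that lags behind.

\begin{Lemma}[Catching up]\label{l:drain}
Let $y_0\le y$, $s<s'<t_c$ and $\tau=\int_s^{s'}F(2y,t)^r\,dt$. Then
\[
F(y,s')\ge\mu(y_0,s)-C\big(\mu(y_0,s')/(y_0\tau)\big)^{1/2}.
\]
\end{Lemma}
\begin{proof}
Let $k$ range over the numbers $2^{-i}y\ge y_0/2$, $i\ge0$. By \eqref{e:rate}, $\partial_t\mathbb E(X\wedge2k)\ge2F(2y)^r\chi_k^2$. Hence $\int_s^{s'}\chi_k^2F(2y)^r\,dt\le k\mu(y_0,s')$. At every time, $\mu(y_0)-F(y)\le\sum_k2\chi_k/k$. Average this inequality against $F(2y)^r\,dt/\tau$ and apply the Cauchy--Schwarz inequality to each term.
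\end{proof}

\begin{Lemma}[The wake]\label{l:wake}
Let $y<y'$, $s<s'<t_c$ and $e=(t_c-s)\chi_y(s)\le1/(4m)$. Then $\chi_y\le2\chi_y(s)$ on $[s,t_c)$, and $F_c(x)-F(x,s)\le2me$ for $x\le y$. Moreover
\[
\chi_{y'}(s')\le2\chi_y(s)+C(y'/y)^2\big(e\chi_y(s)+y\exp(-\Gamma)\big),\qquad\Gamma=y\int_s^{s'}\sum_{z>y'}\rho_zW(z+y')\,dt .
\]
\end{Lemma}
\begin{proof}
The first claim follows from $\chi_y'\le2m\chi_y^2$. The second holds because a particle of size $x$ jumps at rate at most $2mx$.

Choose an increasing $\psi$ with $\psi=0$ on $[0,y/2]$, $\psi=1$ on $[y,\infty)$ and $|\psi''|\le C/y^2$. Let $Z=\sum_{x\le y'}\psi(x)\rho_x/x$. The quantity $\psi(x+z)-\psi(x)-\psi(z)$ is at most $Cxz/y^2$, and it is nonpositive if $x\vee z>y$. Counting also the losses to partners larger than $y'$, we get
\[
Z'\le C\chi_y^2/y^2-Z\,y\sum_{z>y'}\rho_zW(z+y').
\]
Now use $Z(s)\le2/y$ and $\chi_{y'}\le\chi_y+y'^2Z$.
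\end{proof}

\section{The front}\label{s:front}

\subsection{Following the front}
Put $\alpha=1/(100m^2)$ and $M=2^{2/\alpha}$. The number $V>0$ will always be small enough in terms of $m$. We write
\[
L=\log(1/V),\qquad\delta=L^{-3/4}.
\]
Call $(t,\kappa,V)$ a \emph{state} if $t<t_c$ and
\begin{equation}\label{e:state}
\mu(\delta\kappa,t)\ge V,\qquad F(x,t)\le V^{(x/\kappa)^\alpha}\ \text{ for all }x\ge\kappa .
\end{equation}
States with arbitrarily small $V$ exist. Indeed, fix $t\in(0,t_c)$ and a large $x_0$. Choose $x\ge x_0$ minimizing $x^{-\alpha}\log(1/F(x,t))$ within a factor $2^\alpha$, and take $\kappa=2x$, $V=F(x,t)$. By Lemma \ref{l:rw}(b), every state satisfies
\begin{equation}\label{e:time}
F(\delta\kappa V/2,t)\ge V/2,\qquad t_c-t\le V^{-2m-1}/\kappa .
\end{equation}

For $2\le\lambda\le M/2$, let $\sigma_\lambda$ be the last time at which the tail bound in \eqref{e:state} holds with $\lambda\kappa$ in place of $\kappa$. Since $\chi$ blows up, $t\le\sigma_\lambda<t_c$. A \emph{step} takes the state to
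\[
t'=\sigma_{M/2},\qquad\kappa'=M\kappa,\qquad V'=V\wedge\mu(\delta\kappa',t').
\]
The step is \emph{quiet} if $\mu(\delta\kappa',t')\le V+V^2$.

\begin{Lemma}\label{l:step}
In a quiet step the following hold.
\begin{enumerate}
\item[(a)] $F(\kappa V^{3/2},\sigma_{M/4})\le V^{1/(5m)}$.
\item[(b)] $F(\lambda\kappa/8,\sigma_\lambda)\ge V/2$ for $8\le\lambda\le M/4$.
\item[(c)] $\sigma_{32\lambda}-\sigma_\lambda\ge cV^{-\alpha/2}/(\kappa V^m)$ for $\lambda=2^6,2^{11}$.
\item[(d)] $F(4\kappa,\sigma_{2^{11}})\ge V(1-V^{\alpha/5})$.
\end{enumerate}
In every step, $(t',\kappa',V')$ is a state and $V'\ge V(1-V^{\alpha/5})$.
\end{Lemma}
\begin{proof}
Write $p=(x/\lambda\kappa)^\alpha$ and note that $m2^{-\alpha}\ge2.9$. Suppose that at some time $F(x)\le V^p$ whenever $1\le p\le2m$. Then the same holds for $p>2m$, by induction over dyadic ranges of $x$. Indeed \eqref{e:crude} and \eqref{e:time} give
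\[
F(x)\le V^{\lambda^\alpha p}+Cp^{1/\alpha}V^{2.9p-2m-1}\le V^p .
\]
Hence there is $x=x_\lambda$ with $1\le p\le2m$ and $F(x,\sigma_\lambda)\ge V^p/2$. By the tail bound and quietness, $F(x/i,\sigma_\lambda)\le2V^{i^{-\alpha}p}$ for $i=2,4$.

(a) Take $\lambda=M/2$. Then $F(x,\sigma_{M/4})\le V^{2^\alpha p}$, and $\partial_tF(x)\le C\kappa V^{2.9p}$ until $t'$. So $t'-\sigma_{M/4}\ge cV^{-1.9}/\kappa$, and Lemma \ref{l:rw}(b) gives (a). In particular $w:=\kappa V^{3/2}\ge1$.

(b) Apply Lemma \ref{l:edge} on $[x/2,x]$ during $[t,\sigma_\lambda]$, with $q=1$ and $\beta=V^{p+\alpha}$. Here $F_*\le V^{p-3m\alpha}$, so \eqref{e:hyp} follows from (a) and \eqref{e:H1}. The bracket in \eqref{e:edge2} is at most $C\kappa V$. Since $F(x/2,t)\le\beta$, the function $\Psi$ increases by at least $cL$. Thus $\int_t^{\sigma_\lambda}F(x/4)^r\ge cL/(\kappa V)$. Lemma \ref{l:drain} with $y_0=\delta\kappa$ now gives
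\[
F(x/8,\sigma_\lambda)\ge V-CV(\delta L)^{-1/2}\ge V/2.
\]

(c) Apply Lemma \ref{l:edge} on $[2\lambda\kappa,4\lambda\kappa]$ with $q=r$ and $\beta=V^{1+\alpha/2}$. It gives $\Psi'\le C\kappa V^2$. Since $F(2\lambda\kappa,\sigma_\lambda)\le\beta$ and $F(4\lambda\kappa,\sigma_{32\lambda})\ge V/2$, the claim follows from \eqref{e:use}.

(d) Apply Lemma \ref{l:drain} on $[\sigma_{2^6},\sigma_{2^{11}}]$ with $y=4\kappa$ and $y_0=\delta\kappa$, using (b) and (c).

If the step is not quiet, then $V'=V$. So the bound on $V'$ always holds. It implies $V'\ge V^{2^\alpha}$, and hence the new tail bound.
\end{proof}

Iterating gives states $(t_j,\kappa_j,V_j)$ with $\kappa_j=M^j\kappa_0$ and $V_j\ge cj^{-5/\alpha}$. By \eqref{e:time} and Lemma \ref{l:rw}(c), $t_j\uparrow t_c$ and $V_j\downarrow0$. Moreover, for some $C_0$ and all large $j$ and $x$,
\begin{equation}\label{e:apriori}
V_j\ge(\log\kappa_j)^{-C_0},\qquad F_c(x)\ge(\log x)^{-C_0}.
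\end{equation}

\noindent\textbf{Rescaled units.} In step $j$ we often drop the index and rescale. Sizes are divided by $\kappa$, and time is multiplied by $\kappa V^m$. Masses, fluxes, $\rho$, $F$, $\mu$ and $H$ are divided by $V$, and $W$ is divided by $V^r$. The total mass is then $1/V$. Formulas \eqref{e:rate} and \eqref{e:edge} are unchanged. Products of two values of $F$ in the bounds on $H$ acquire a factor $V$, and the last term of \eqref{e:edge2} acquires a factor $1/V$. A rescaled quantity is \emph{negligible} if it is $O(V^c)$.

\subsection{A first bound on absorption}\label{s:first}
This subsection uses rescaled units. Put $\Delta=M\delta$ and
\[
A(s)=\sum_{y>4}\rho_yW(y+\Delta).
\]
A particle of size $x\le\Delta$ jumps above $4$ at rate at least $2xA$.

\begin{Proposition}\label{p:first}
If $j$ is large and step $j$ is quiet, then $\int_t^{t'}A\,ds>L^2$.
\end{Proposition}
\begin{proof}
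Suppose not. We show that the front concentrates near one size and then doubles quickly. We then show that some particles lag behind for so long that $\int A>L^2$ after all. Put
\[
u=V^{\alpha/(4m)},\qquad\nu=u^{1/10},\qquad\eta=L^{-2/3},\qquad T=\exp(L^{7/10}).
\]
A negligible quantity stays negligible when multiplied by a fixed power of $T$.

\medskip\noindent\textbf{Step 1: The front concentrates.}
By Lemma \ref{l:step}(c), $A(s_1)\le u^m$ for some $s_1\in[\sigma_{2^{11}},\sigma_{2^{16}}]$. At that time let $b$ be least with $\rho((4,b])\ge u$. Since $A\ge uF(b+\Delta)^r$, we get $F(b+\Delta)\le u$. By Lemma \ref{l:step}(d), $\rho([b,b+\Delta])\ge1-3u$. The tail bound gives $b\le2^{17}$.

By quietness, $\mu(\Delta)\le1+V$. So throughout $[s_1,t']$,
\begin{equation}\label{e:light}
\sum_{y<b}\rho_y(1\wedge y/\Delta)\le4u,
\end{equation}
and mass at most $4u$ enters $[b,\infty)$. By symmetry, the expected total displacement of particles in $[b,3b]$ by partners smaller than $b$ is at most $Cu$.

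Call sizes in $O=[b,b+2\Delta]$ \emph{old}. Put $Q=\rho(O)$ and $h=\rho([2b,\infty))$. Consider the particles which, after $s_1$, enter $O$, or leave $O$ by a partner smaller than $b$, or visit $(b+2\Delta,2b)$. Their mass is at most $Cu/\Delta\le\nu^5$. Thus
\begin{equation}\label{e:Qh}
Q+h=1+O(\nu^5),\qquad A\ge Qh^r .
\end{equation}

\noindent\textbf{Step 2: Only one doubling occurs.}
By Lemma \ref{l:step}(b), $F(3b,\sigma_{M/4})\ge1/2$. So $h$ reaches $\nu$ and $\eta$ at times $s_2<s_3<\sigma_{M/4}$. Let $\Phi$ be the average of $F$ over $[2.2b,2.4b]$. On $[s_1,s_2]$,
\[
\Phi'\le CF(1.1b)W(2.2b)\le C\nu W(2.2b),\qquad h'\ge Q^2W(2.2b).
\]
Hence $F(2.4b,s_2)\le C\nu^2$.

Apply Lemma \ref{l:edge} on $[2.4b,2.8b]$ with $q=r$, $\beta=\nu^2$ and $w=V^{3/2}$. By Lemma \ref{l:step}(a) it applies on $[s_2,\sigma_{M/4}]$, and there $\Psi'\le Ch$. By \eqref{e:Qh}, $\int_{s_2}^{s_3}h\le CL^2\nu^{1-r}$. Both this and $T$ are $o(\beta^{1-r})$. So by \eqref{e:use}, $F(2.8b)\le C\nu^2$ until $(s_3+T)\wedge\sigma_{M/4}$. It follows that $s_3+T<\sigma_{M/4}$, and that $W(3b)$ is negligible until $s_3+T$.

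Shift time so that $s_3=0$. Put $s_4=L^{m+4}$ and $s_5=L^2s_4$. Since $h$ increases, \eqref{e:Qh} gives
\begin{equation}\label{e:Q}
Q\le L^{-2}\ \text{ and }\ h\ge1/2\ \text{ on }[s_4,T],\qquad\int_{s_4}^TQ\le CL^2 .
\end{equation}
Let $x_*$ be the largest size with $\rho([x_*,b+2\Delta])\ge\eta$ at time $0$.

\medskip\noindent\textbf{Step 3: Old particles drift upwards.}
For $d\le1$ put
\[
\ell(d,s)=\sum_{y\le2}\rho_y(1\wedge y/d)=\mu(d,s)-F(2,s),\qquad\Lambda(d,s)=\int_0^s\ell(d,\cdot).
\]
Up to an additive error $O(u)$, $\ell$ increases in $s$. Let $w=\kappa^{-1}\exp(V^{-1/(4C_0)})$. By Lemma \ref{l:rw}(c), \eqref{e:crude}, \eqref{e:time} and \eqref{e:apriori}, throughout the step
\begin{equation}\label{e:w}
VF(w)\le CL^{-1/(2m-1)},\qquad F(wV^{-3})\ge3 .
\end{equation}

Let $K_0=L^{1/(4m)}$ and $\tau_0=s_5$. Given $\tau_i<T$, let $d_i$ be the largest $d$ with $\Lambda(d,\tau_i)=K_0$. By \eqref{e:light} and \eqref{e:w}, it exists and $wV^{-3}\le d_i<1$. Let $\tau_{i+1}$ be the first time at which $\Lambda(d_i,\cdot)=2K_0$, or $T$ if that is earlier.

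There are at most $CL$ of these intervals. Indeed $d_{i+1}\ge2d_i$, so at most $CL$ of them have $d_i\ge V^{2m+4}$. For smaller $d_i$, \eqref{e:time} shows that the mass of particles that jump from a size below $d_i$ is negligible. Then $\ell(d_i,\cdot)$ is constant up to a negligible error, and $\tau_{i+1}\ge(3\tau_i/2)\wedge T$.

After $s_4$, an old particle takes each partner $y\le2$ at rate at least $c\rho_y$. Let $\Sigma$ be the pure jump process that vanishes until $s_4$ and then jumps by $y\le2$ at rate $c\rho_y(s)$. Since $\Lambda(d_i,s_4)\le2K_0/L^2$,
\[
\mathbb P(\Sigma(\tau_i)<d_i)\le\mathbb E\exp(1-\Sigma(\tau_i)/d_i)\le\exp(1-cK_0).
\]
Define $z(s)=x_*+d_i$ on $[\tau_i,\tau_{i+1})$. By a union bound,
\begin{equation}\label{e:drift}
\mathbb P\big(x_*+\Sigma(s)\ge z(s)\text{ for all }s\in[s_5,T)\big)\ge1/2 .
\end{equation}

\noindent\textbf{Step 4: Particles above $z(s)$ rarely merge with each other.}
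We claim that
\begin{equation}\label{e:stall}
W(2z(s),s)\le C\eta^r\qquad\text{for }s\in[\tau_i,\tau_{i+1}-V^{1/2}].
\end{equation}
The excluded times have negligible total length. Write $d=d_i$.

First, $F(2x_*+d/2,s_4)\le C\eta$. To see this, note that $F(x_*,0)\le3\eta$. During $[0,s_4]$, partners $y\le2$ displace a mass of at most $C\Lambda(d,s_4)\le\eta$ in $[b,3b]$ by more than $d/4$. So mass $O(\eta)$ visits $O\cap(x_*+d/4,\infty)$. By symmetry, mass $O(\eta)$ of old particles takes a partner from that set. Up to a negligible mass, every other particle in $[b,\infty)$ at time $s_4$ has taken at most one partner larger than $2$, and that partner is at most $x_*+d/4$. Such a particle has size at most $2x_*+d/2$.

Next put $e=d/(8m)$, $a_k=2x_*+d/2+2ke$ and $\beta_k=\eta\vee L^{-k/(2m)}$. We show by induction that $F(a_k,s)=O(\beta_k)$ for $0\le k\le2m$. The case $k=0$ is trivial. For $k\ge1$, apply Lemma \ref{l:edge} on $[a_k-e,a_k]$ during $[s_4,s]$, with $q=r$ and $\beta=\beta_k$. Since $s\le\tau_{i+1}-V^{1/2}$, we have $\ell(d,\cdot)\le CK_0V^{-1/2}$ until time $s$. Hence $VF(e/2)$ is negligible. So \eqref{e:hyp} follows from \eqref{e:H2} with $w'=e/2$, from \eqref{e:w}, and from the induction hypothesis.

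In \eqref{e:edge}, partners $y\le2$ contribute $O(\ell(d,\cdot))$, and pairs of old sizes contribute $O(Q^2)$. The term containing $w$ is negligible because $w\le V^3d$. All other terms are negligible by Steps 1 and 2. By \eqref{e:Q}, $\Psi$ increases by $O(K_0)=o(\beta_k^{1-r})$. Now \eqref{e:use} completes the induction. Thus $F(2x_*+d,s)\le C\eta$, and \eqref{e:H2} gives \eqref{e:stall}.

\medskip\noindent\textbf{Step 5: Enough old particles survive.}
Let
\[
\psi_s(x)=\mathbb P\big(x+\Sigma(s')-\Sigma(s)\ge z(s')\text{ for all }s'\in[s\vee s_5,T)\big),
\]
and put $S=\sum_{x\in O}\rho_x\psi_s(x)$ and $U=Q-S$. By \eqref{e:drift}, $S(0)\ge\eta/2$.

The function $\psi_s$ is increasing, and $\psi_s(x+\Sigma(s))$ is a submartingale. Hence the time dependence of $\psi$ and the jumps by $y\le2$ together only transfer mass from $U$ to $S$, apart from entrances to $O$ and exits from it. These have negligible flux. So do the jumps from $O$ with a partner larger than $2$ that is not old. We omit these errors, and the times excluded in \eqref{e:stall}, from the inequalities below. This is legitimate as long as $S\ge T^{-2}$, a bound that is maintained by \eqref{e:ratio}.

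Put $b'=b+2\Delta$. The function $x\mapsto\sum_{y\in O}\rho_yW(x+y)$ decreases, while $\psi_s$ increases. Chebyshev's association inequality therefore gives $(\log S)'\ge(b'/b)(\log Q)'$. Also $Q'\ge-CQ^2$, so $Q\ge c/T$. Since $\Delta\log T\to0$,
\begin{equation}\label{e:ratio}
S\ge\eta Q/4\quad\text{on }[0,T).
\end{equation}
In particular $R=U/S$ satisfies $\Delta R\le4\Delta/\eta\to0$.

Now let $s\ge s_5$, so that $\psi_s$ vanishes below $z(s)$. Consider the decreasing function
\[
x\mapsto\sum_{y\in O}\rho_y(1-\psi_s(y))W(x+y).
\]
Let $\gamma$ be its average over $O$ with weights $\rho_x\psi_s(x)$. Its average with weights $\rho_x(1-\psi_s(x))$ is at least $\gamma$, again by Chebyshev's inequality. Using \eqref{e:stall},
\[
S'\ge-2b'\gamma S-C\eta^rS^2,\qquad U'\le-2b\gamma(U+S).
\]
It follows that $R'\le-2\gamma(b-2\Delta R)+C\eta^rU\le-b'\gamma+C\eta^rU$. Hence
\[
(2R-\log S)'\le C\eta^rQ .
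\]
At time $s_5$ we have $Q\ge c/s_5$, so $2R-\log S\le CL^{2/3}$. By \eqref{e:Q} and $r\ge2$, it then increases by at most $C\eta^rL^2\le CL^{2/3}$. Thus $Q\ge S\ge\exp(-CL^{2/3})$ on $[s_5,T)$. Since $T=\exp(L^{7/10})$, this contradicts \eqref{e:Q}.
\end{proof}

\subsection{The wake freezes}
We return to the original units. Put
\[
y_j=\delta_j\kappa_j/4,\qquad\omega_j=\chi_{y_j}(t_j)/y_j .
\]
Suppose that $\omega_j\le\exp(-L_j^{6/5})$. Then Lemma \ref{l:wake} and \eqref{e:time} give
\begin{gather}
\omega_{j+1}\le\omega_j/2+C\exp(-\Gamma_j),\qquad\Gamma_j=y_j\int_{t_j}^{t_{j+1}}\sum_{z>y_{j+1}}\rho_zW(z+y_{j+1})\,dt,\label{e:rec}\\
F_c(x)-F(x,t_j)\le\omega_jV_j^{-C}\quad(x\le y_j),\qquad F_c(y_{j-1})-F_c(y_j)\le\omega_jV_j^{-C}.\label{e:frozen}
\end{gather}

\begin{Proposition}\label{p:freeze}
For all large $j$, step $j$ is quiet, $\omega_j\le\exp(-L_j^{6/5})$, and $F_c(y_j)\le V_j+V_j^3$.
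\end{Proposition}
\begin{proof}
In a quiet step with $j$ large, Proposition \ref{p:first} gives $\Gamma_j\ge L^{5/4}/4$. With $e=\exp(-L^{5/4}/2)$, it also gives
\[
\mu(\delta\kappa',t')\ge\sum_x\rho_x(t)\big(1-\exp(-2L^2x/\kappa)\big)\ge(1-e)\big(F(y_j,t)+\omega_j\big).
\]
On the other hand $V\le\mu(\delta\kappa,t)\le F(y_j,t)+\omega_j/4$. A step with $V'<V$ is quiet, so it satisfies
\begin{equation}\label{e:drop}
\omega_j\le Ce,\qquad V'\ge F(y_j,t)-e .
\end{equation}

Since $V_j\to0$, such a step occurs at an arbitrarily large index. We start the induction there. Suppose that step $j$ is quiet and $\omega_j\le\exp(-L_j^{6/5})$. By \eqref{e:rec}, the bound on $\omega$ passes to $j+1$. The inequality $F_c(y_{j+1})\le V_{j+1}+V_{j+1}^3$ follows from \eqref{e:frozen} and \eqref{e:drop} if $V_{j+1}<V_j$. Otherwise it is inherited from $j$. Finally, $\mu(y_{j+1},\cdot)\le F_c(y_{j+1})+2\omega_{j+1}$ on $[t_{j+1},t_c)$, so step $j+1$ is quiet.
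\end{proof}

\section{Proof of the main results}\label{s:main}

From now on $j$ is large. We use the rescaled units of step $j$ unless stated otherwise. Put
\[
J_j=[t_j,t_{j+1}],\qquad I_j=J_{j-1}\cup J_j,\qquad T_*=V^{-(m-2)},\qquad N=V^{-2m-4}.
\]
The \emph{front} is the set of sizes $(M^{-2},M]$. A partner, or the corresponding jump, is \emph{small} if it is at most $y_{j-1}$, \emph{large} if it exceeds $M^{-2}$, and \emph{medium} otherwise.

We record some consequences of Lemma \ref{l:step} and Proposition \ref{p:freeze}. Throughout $I_j$ the front has mass $1+O(V^{\alpha/6})$, and $W(z)\le C$ for $z>M^{-2}$. The quantities $F(M)$ and $\sum_{y\le M^{-2}}y\rho_y$ are $O(V^{\alpha/6})$, and so is the total mass entering $(M^{-2},\infty)$. By symmetry, the flux of medium jumps from the front is at most $V^{\alpha/7}$. The same bound holds for the expected displacement of front particles by small and medium jumps.

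A particle makes at most $M^3$ large jumps from the front. All but a negligible mass of the front makes at least one during $J_j$, since it moves from below $1$ to above $4$. Finally, $F_c(N^{-2})\le2$, because $V_i/V_j\to1$ when $|i-j|\le CL$.

These facts give a lower bound on the duration of a step:
\begin{equation}\label{e:long}
|J_j|\ge cT_* .
\end{equation}
Indeed, apply Lemma \ref{l:edge} with $a=2^{1/\alpha}$, $a'=2a$, $q=r$, $\beta=4V$ and $w=N^{-2}$. Then $\Psi'\le C$. We have $F(a,t_j)\le V$ by \eqref{e:state}, and $F(a',t_{j+1})\ge1/2$ by Lemma \ref{l:step}(b). So \eqref{e:long} follows from \eqref{e:use}.

\subsection{Slow fronts become diffuse}
We use two properties. The parameter $\eta$ is now small and fixed as $j\to\infty$.

\smallskip\noindent$\Slow_j(\eta,T)$: in every subinterval of $J_j$ of length at most $T$, the flux of large jumps from the front is at most $\eta$.

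\smallskip\noindent$\Diff_j(\eta,\theta)$: there is $w\in[1/\kappa,N^{-3}]$ such that the following holds at every $s\in I_j$, with $D=N^2w$. First, $F(w)\le5$ and $\rho((w,y_{j-1}])\le4\theta$. Second, after removing a set of particles of mass at most $\eta$, every interval of length $10D$ contains front mass at most $V$.

\smallskip
Note that $\Slow_j(\eta,c\eta)$ always holds. By \eqref{e:time}, only a negligible mass makes more than $N$ jumps from the front during $I_j$. So $\Diff_j(\eta,\theta)$ has the following consequence.
\begin{equation}\label{e:static}
\parbox{0.85\textwidth}{In a time $\eta/\theta$, the mass of front particles that are displaced by more than $D$ by small and medium jumps is at most $C\eta$.}
\end{equation}

Put $g=M^{-2}/4$ and
\[
A_j=\int_{J_j}\sum_{y>M^{-2}}\rho_yW(y+g)\,ds.
\]
In \eqref{e:rec} we have $\Gamma_j\ge\delta A_j/4$.

\begin{Lemma}\label{l:haz}
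Assume $\Slow_j(\eta,T)$. Then, outside a set of mass $C\eta$, the particles in the front at time $t_j$ satisfy
\[
\int_{J_j}W(X+g)\mathbf 1\{X\le M\}\,ds\ge\eta^rT .
\]
In particular $A_j\ge\eta^rT/2$.
\end{Lemma}
\begin{proof}
Cover the front by boundedly many intervals $(\xi-g,\xi]$. A large jump from such an interval lands above $\xi+g$. Let $s_\xi$ be the first time in $J_j$ at which $F(\xi+g)\ge\eta$, or $t_{j+1}$ if there is none. Mass at most $2\eta$ makes a large jump from the interval during $J_j\cap[t_j,s_\xi+T]$. A particle that does so later has $X\le\xi$ throughout $[s_\xi,s_\xi+T]$. During that time $W(X+g)\ge\eta^r$.
\end{proof}

In the next lemma and in Proposition \ref{p:iter}, we take
\[
L^{6/5}/5\le B\le V^{-\alpha/10},\qquad K=\lfloor c_1B/L\rfloor\ge B^{1/7},
\]
where $c_1=c_1(m)$ is small.

\begin{Lemma}\label{l:diff}
Suppose that $\omega_i\le e^{-B}$ for all $i\le j$ with $V_i\le4V_j$. Suppose also that $\Slow_i(\eta,T)$ holds for $j-K-1\le i\le j-2$, where $c\le T\le T_*$. Then $\Diff_j(C\eta,\theta)$ holds with $\theta=C(\eta)/(KT)$. The constant in $C\eta$ depends only on $m$.
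\end{Lemma}
\begin{proof}
Note that $V^C\le\theta\le1$, and that $V_i/V_j\to1$ over the $K$ steps involved. Let $w$ be the largest $y_i$ with $F_c(y_i)\ge F_c(y_j)+2\theta$. Put $w_1=N^3w$ and $\varphi=e^{-B}V^{-C}$. By \eqref{e:frozen}, the following hold during $J_i$ for $j-K-1\le i\le j$:
\begin{equation}\label{e:res}
\begin{gathered}
F(w)\le5,\qquad\rho((w,y_{i-1}])\le4\theta,\qquad\rho((w_1,y_{i-1}])\ge\theta,\\
\rho([x,2x]\cap(w,y_{i-1}])\le C\varphi\quad\text{for all }x .
\end{gathered}
\end{equation}

Follow a particle that lies in the front of step $j-K-1$ at time $t_{j-K-1}$, and call its size then $X_0$. During $J_i$, the words front, small, medium and large refer to step $i$. Generate the jumps by thinning a Poisson process of \emph{candidates} $(t,y)$, of intensity $2m\kappa_{i+1}\rho_y(t)\,dt$ on $J_i$ in the original units. This is valid as long as the particle stays in the front. By \eqref{e:time} and $K\le V^{-\alpha/10}$, outside a negligible mass the particle stays in the front, makes no medium jump, and meets at most $N$ candidates before $t_{j+1}$.

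By Markov's inequality, outside mass $C\eta$ the bound of Lemma \ref{l:haz} holds in at least half of the first $K$ steps. By \eqref{e:res}, the compensator of the number of small jumps larger than $w_1$ is then at least $c\theta K\eta^rT$. If $C(\eta)$ is large, such a jump therefore occurs before $t_{j-1}$, outside a further mass $\eta$. Remove all these exceptional particles.

For a remaining particle and $s\in I_j$, write $X(s)=X_0+Y+Z$. Here $Y$ is a sum of at most $M^3(K+2)$ large candidates, and $Z\ge w_1$ is a sum of at most $N$ small ones. Condition on $X_0$ and the large candidates. There are then at most $N^{CK}$ possible values of $Y$.

Fix one of them, and an interval of length $10D$. If $X(s)$ lies in that interval, then $Z\in[x,2x]$ for a determined $x\ge w_1/2$. So some small candidate lies in $[x/N,2x]$. The small candidates are independent of the conditioning. By \eqref{e:res}, this event has probability at most $CNL\varphi$. The interval thus has mass at most $N^{CK}e^{-B}$, which is at most $V$ if $c_1$ is small.
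\end{proof}

\subsection{Diffuse fronts are slow}
We first show that in a diffuse front a few large pairs start a chain of mergers.

\begin{Lemma}\label{l:amp}
Fix $p\in(0,1/2)$ and assume $\Diff_j(\eta,\theta)$ with $\eta\le c(m)p$. There is $C(p)$ with the following property. Let $[s,s+T]\subset I_j$ with $\theta T\le\eta$. Suppose that at time $s$,
\[
\rho((M^{-2},\xi])\ge p,\qquad H(2\xi+2D)^{r-1}T\ge C(p).
\]
Then the flux of large jumps from the front during $[s,s+T]$ is at least $p/4$.
\end{Lemma}
\begin{proof}
Suppose not. By \eqref{e:static} there is a set of front particles of mass $p/2$, with sizes at most $\xi$ at time $s$, that move by at most $D$ during the interval. We may assume that at time $s$ this set has mass at most $V$ in each interval of length $10D$. Working downwards in size, choose subsets $G_1,\dots,G_k$ of it, with $k=\lceil C\log L\rceil$. We require that $G_i$ has mass at least $cp2^{-i}$ and lies more than $2D$ above $G_{i+1}$.

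Let $u_0=H(2\xi+2D,s)$. Use consecutive time intervals of lengths $2^{-i}T$, $i\ge1$. Suppose that during the $i$th of them, $H\ge u_{i-1}$ at every sum of two sizes of particles of $G_i$. By \eqref{e:rate}, a mass of at least
\[
u_i=cp^28^{-i}Tu_{i-1}^r
\]
then jumps to such sums. This mass lies above all sums from $G_{i+1}$, so the argument can be repeated.

The numbers $v_i=u_i^{r-1}T$ satisfy $v_i=(cp^28^{-i})^{r-1}v_{i-1}^r$. If $v_0\ge C(p)$, then $v_i\ge\exp(r^i)$ for all $i$. Since $T\le N$, we get $u_k>2$. This contradicts $F(M^{-2})\le2$.
\end{proof}

\begin{Lemma}\label{l:slow}
For every $\eta_1>0$ there are $\eta,c>0$ such that, for large $j$, $\Diff_j(\eta,\theta)$ implies $\Slow_j\big(\eta_1,c(\theta^{-1}\wedge T_*)\big)$.
\end{Lemma}
\begin{proof}
We fix constants in this order: $p$ small in terms of $\eta_1$; then $n_1=\lceil10M^3/p\rceil$; then $n_2$ large; then $k$ and $E$ large and $\eta$ small.

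Let $T=(\eta/\theta)\wedge c_2T_*$. By \eqref{e:long}, we can take $c_2$ so small that $T\le|J_{j-1}|$ and $T^{-1/(r-1)}\ge10V$. We may assume that $T$ exceeds any given constant, since otherwise $\Slow_j(\eta_1,c\eta_1)$ suffices. Fix $t\in J_j$. For $0\le i\le k$ put
\[
u_i=E^iT^{-1/(r-1)},\qquad\zeta_i=3M\wedge\inf\{\zeta:F(\zeta,t)\le u_i\}.
\]
Then $4M^{-2}\le\zeta_k\le\dots\le\zeta_0$.

\medskip\noindent\textbf{Step 1: A gap containing few pairs.}
There is $i\in\{1,\dots,k\}$ such that, throughout $[t-T,t]$, the pairs of front sizes with sum in $[\zeta_i-2D,\zeta_{i-1}+D]$ have $\rho\otimes\rho$-measure at most $C(1/k+\eta)$.

To see this, record the size of each front particle at time $t-T$ and after each of its large jumps from the front. The mean measure $\bar\rho$ of these records has bounded mass. Choose $i$ with $\bar\rho*\bar\rho([\zeta_i,\zeta_{i-1}))\le C/k$. By \eqref{e:static}, all but mass $C\eta$ of the front stays within $D$ above its latest record. This handles sums in $[\zeta_i+2D,\zeta_{i-1})$. The two remaining intervals have length $O(D)$, and so have measure $O(\eta)$ by $\Diff_j$.

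\medskip\noindent\textbf{Step 2: The mass above this gap was present much earlier.}
Apply Lemma \ref{l:edge} on $[\zeta_i-2D,\zeta_i-D]$ during $[t-T,t]$, with $q=r$ and $\beta=u_i/4$. Condition \eqref{e:hyp} holds because $F(w)\le5$ and $\beta\ge10V$.

In \eqref{e:edge}, the pairs from Step 1 contribute $O(1/k+\eta)$. Front pairs with a larger sum have $W\le Cu_{i-1}^r$, and so contribute $O(E^{-r})$. Small partners larger than $w$ contribute $O(\theta)=O(\eta)$. The rest is negligible. We can thus arrange that $\Psi'\le1/(rn_2)$.

Put $s=n_2u_i^{1-r}\le T$. Since $F(\cdot,t)>u_i$ on the interval, $-\Psi(t)\le u_i^{1-r}/(r-1)$. Hence $-\Psi(t-s)\le2u_i^{1-r}/(r-1)$, which gives
\[
F(\zeta_i-2D,t-s)\ge u_i/4 .
\]

\noindent\textbf{Step 3: Few particles are able to merge quickly.}
Put $\xi=\zeta_k/2-2D$. We claim that $\rho((M^{-2},\xi])\le2p$ at time $t-s/2$. Otherwise this mass is at least $p$ throughout $[t-s,t-s/2]$. Cut that interval into $n_1$ equal parts. By Step 2, $H(2\xi+2D)\ge u_i/4$ on each of them. If $n_2$ is large, Lemma \ref{l:amp} applies to each part. The total flux of large jumps is then at least $n_1p/4>2M^3$, which is impossible. This proves the claim. In particular $\zeta_k<3M$, so $F(\zeta_k,t)\le u_k$.

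Now consider the large jumps from the front during $[t-u_k^{1-r},t]\subset[t-s/2,t]$. Those landing above $\zeta_k+D$ have $W\le Cu_k^r$, so their flux is at most $Cu_k$. In each of the others, the particle or its partner has size at most $\xi+3D$. By the claim, $\Diff_j$ and symmetry, their flux is at most $C(p+\eta)$. The total is at most $\eta_1$. Since $u_k^{1-r}=E^{-k(r-1)}T$, the lemma follows.
\end{proof}

\subsection{Iteration}

\begin{Proposition}\label{p:iter}
For each fixed small $\eta>0$ and all large $j$, the properties $\Slow_j(\eta,cT_*)$ and $\Diff_j(\eta,\theta_j)$ hold, where $\theta_jT_*\to0$. Moreover $A_j\ge cT_*$ and $|J_j|\asymp T_*$.
\end{Proposition}
\begin{proof}
Suppose that $\omega_i\le e^{-B}$ for all $i\le j$ with $V_i\le5V_j$. Fix an integer $k$. Start from the trivial property $\Slow_i(\eta',c\eta')$, for $j-k(K+1)\le i\le j$, and apply Lemmas \ref{l:diff} and \ref{l:slow} alternately $k$ times. Each round multiplies the time scale by $cK$, until it reaches order $T_*$. The finitely many values of $\eta'$ are chosen backwards from $\eta$. Using also Lemma \ref{l:haz}, we obtain
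\begin{equation}\label{e:boot}
\Slow_j\big(\eta,c(K^k\wedge T_*)\big),\qquad A_j\ge c(K^k\wedge T_*),\qquad c=c(k,\eta).
\end{equation}
With $k=14$ this gives $\Gamma_j\ge c\delta B^2\ge10B$.

For a small fixed $v_0$ define
\[
B(v)=v^{-\alpha/10}\wedge\big((\log1/v)^{6/5}\vee(v_0/v)\big).
\]
We claim that $\omega_j\le e^{-B(V_j)}$ for all large $j$. As long as $v_0/V_j\le L_j^{6/5}$, this is Proposition \ref{p:freeze}. Afterwards we use induction. Since $B(5v)\ge B(v)/5$, the previous paragraph applies with $B=B(V_j)/5$. So \eqref{e:rec} gives
\[
\omega_{j+1}\le\tfrac12e^{-B(V_j)}+Ce^{-2B(V_j)}\le e^{-B(V_{j+1})}.
\]
The last inequality holds because $B(V_{j+1})-B(V_j)\to0$, by Lemma \ref{l:step}.

Eventually $B(V_j)=V_j^{-\alpha/10}$. Then $K^k\ge T_*$ for a fixed $k$. So \eqref{e:boot} and Lemma \ref{l:diff} give the assertions about $\Slow_j$, $\Diff_j$ and $A_j$.

It remains to show that $|J_j|\le CT_*$. At any time in $J_j$, $\Diff_j$ provides $\xi$ with $\rho((M^{-2},\xi])\ge1/4$ and $F(\xi+D)\ge1/4$. By \eqref{e:W}, $H(2\xi+2D)\ge V/16$. By Lemma \ref{l:amp}, every subinterval of length $CT_*$ therefore carries a flux of large jumps of at least $1/16$. The total flux is at most $2M^3$. Together with \eqref{e:long}, this completes the proof.
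\end{proof}

\subsection{The critical and barely subcritical regimes}
We now use the original units. Proposition \ref{p:iter} gives
\begin{equation}\label{e:eps}
t_c-t_j\asymp V_j^{2-2m}/\kappa_j .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:crit}]
Put $f_j=F_c(\kappa_j)$. By Lemma \ref{l:step}(d) and Proposition \ref{p:freeze}, $f_j/V_j\to1$. We claim that for large $j$,
\begin{equation}\label{e:two}
f_j-f_{j+1}\le\exp(-cf_j^{2-m}),\qquad f_{j-1}-f_{j+1}\ge\exp(-Cf_j^{2-m}).
\end{equation}

Let $\tilde\omega_j=\chi_{\kappa_{j-4}}(t_j)/\kappa_{j-4}$. Lemma \ref{l:wake} on $J_j$, with $y=y_j$ and $y'=\kappa_{j-3}$, shows that $\tilde\omega_{j+1}$ is smaller than every fixed power of $V_j$. We may therefore also apply that lemma with $y=\kappa_{j-4}$ and $y'=\kappa_{j-3}\le g\kappa_j$. This gives
\[
\tilde\omega_{j+1}\le\tilde\omega_j/2+Ce^{-cA_j}.
\]
Since $A_j\ge cV_j^{2-m}$ and $V_j-V_{j+1}$ is smaller than every power of $V_j$ (see the proof of Proposition \ref{p:freeze}), we get $\tilde\omega_j\le\exp(-cV_j^{2-m})$. As in \eqref{e:frozen}, $f_{j-5}-f_{j-4}\le\tilde\omega_jV_j^{-C}$. This proves the first bound in \eqref{e:two}.

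For the second, note that mass at least $V/2$ lies in $(\kappa_{j-1},\kappa_j]$ at time $t_j$. While such a particle has size at most $2\kappa_j$, its jumps are dominated by a Poisson process of intensity $C\kappa_jV^r\rho_y(t)\,dt$. Recall that $F_c(\kappa_j/N^2)\le2V$. By \eqref{e:eps}, with probability at least $e^{-CT_*}$ this process has no point with $y>\kappa_j/N^2$ before $t_c$. Independently, with probability at least $1/2$, its other points sum to less than $\kappa_j$. So $F_c(\kappa_{j-1})-F_c(2\kappa_j)\ge Ve^{-CT_*}/4$, which proves \eqref{e:two}.

By \eqref{e:two}, for small $v$ the number of $j$ with $f_j\in(v/2,v]$ lies between $\exp(cv^{2-m})$ and $\exp(Cv^{2-m})$. Hence $f_j^{2-m}\asymp\log j\asymp\log\log\kappa_j$. Since $F_c$ is monotone and tends to $0$, the first assertion of the theorem follows.

Now let $t_c-\eps\in J_j$. Then $\chi(t_c-\eps)\asymp\kappa_jV_j$. The lower bound follows from Lemma \ref{l:step}(d) for step $j-1$. The upper bound follows from quietness and the tail bound at time $t_{j+1}$. By \eqref{e:eps}, $\chi(t_c-\eps)\asymp V_j^{3-2m}/\eps$ and $\log\log1/\eps\asymp\log j\asymp V_j^{2-m}$. This gives the second assertion.
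\end{proof}

\subsection{The giant component}
\begin{proof}[Proof of Theorem \ref{t:giant}]
For fixed $k$, Theorem \ref{t:rw} shows that the proportion of vertices in components larger than $k$ at time $t_c$ converges in probability to $F_c(k)$.

For the lower bound take $k=\lceil\eps^{-2}\rceil$ and $v=F_c(k)/2$. By Theorem \ref{t:crit}, $4/(kv^{2m-1})<\eps$ when $\eps$ is small. Lemma \ref{l:rw}(a) then gives $|\mathcal C_1(t_c+\eps)|\ge vn/(2m)^2$ with high probability.

For the upper bound take $k=\lceil\eps^{-1/2}\rceil$. Each edge moves at most $2k$ vertices into components larger than $k$. So with high probability $|\mathcal C_1(t_c+\eps)|\le(F_c(k)+3k\eps)n$. Theorem \ref{t:crit} shows that both bounds have the required order.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADS} D. Achlioptas, R. M. D'Souza and J. Spencer, \emph{Explosive percolation in random networks}, Science 323 (2009), 1453--1455.
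\bibitem{BBW1} S. Bhamidi, A. Budhiraja and X. Wang, \emph{Bounded-size rules: The barely subcritical regime}, Combin. Probab. Comput. 23 (2014), 505--538.
\bibitem{BBW2} S. Bhamidi, A. Budhiraja and X. Wang, \emph{The augmented multiplicative coalescent, bounded size rules and critical dynamics of random graphs}, Probab. Theory Related Fields 160 (2014), 733--796.
\bibitem{BF} T. Bohman and A. Frieze, \emph{Avoiding a giant component}, Random Structures Algorithms 19 (2001), 75--85.
\bibitem{dC} R. A. da Costa, S. N. Dorogovtsev, A. V. Goltsev and J. F. F. Mendes, \emph{Solution of the explosive percolation quest: Scaling functions and critical exponents}, Phys. Rev. E 90 (2014), 022145.
\bibitem{DFT} M. Deaconu, N. Fournier and E. Tanr\'e, \emph{A pure jump Markov process associated with Smoluchowski's coagulation equation}, Ann. Probab. 30 (2002), 1763--1796.
\bibitem{DN} R. M. D'Souza and J. Nagler, \emph{Anomalous critical and supercritical phenomena in explosive percolation}, Nature Physics 11 (2015), 531--538.
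\bibitem{ER} P. Erd\H os and A. R\'enyi, \emph{On the evolution of random graphs}, Magyar Tud. Akad. Mat. Kutat\'o Int. K\"ozl. 5 (1960), 17--61.
\bibitem{FL} E. J. Friedman and A. S. Landsberg, \emph{Construction and analysis of random networks with explosive percolation}, Phys. Rev. Lett. 103 (2009), 255701.
\bibitem{HD} B. Hoagland and R. Durrett, \emph{Critical behavior of two-choice rules: a class of Achlioptas processes}, arXiv:2305.05837.
\bibitem{RW1} O. Riordan and L. Warnke, \emph{Achlioptas process phase transitions are continuous}, Ann. Appl. Probab. 22 (2012), 1450--1464.
\bibitem{RW2} O. Riordan and L. Warnke, \emph{The evolution of subcritical Achlioptas processes}, Random Structures Algorithms 47 (2015), 174--203.
\bibitem{RW3} O. Riordan and L. Warnke, \emph{The phase transition in bounded-size Achlioptas processes}, arXiv:1704.08714.
\bibitem{SW} J. Spencer and N. Wormald, \emph{Birth control for giants}, Combinatorica 27 (2007), 587--628.
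\end{thebibliography}
\end{document}
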